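\documentclass[12pt]{article}
\title{Between Poisson and Sine$_\beta$:\\ the critical power-law random band matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{palatino}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ev}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sineb}{\operatorname{Sine}_\beta}
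\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}

\begin{document}
\maketitle

\begin{abstract}
Random matrices with entries of size $1/|x-y|$ are the standard model for the critical point of the Anderson transition. We study the real Gaussian version with an arbitrarily small Cauchy component on the diagonal. At every coupling strength and energy, the level compressibility and the normalized entropy of the eigenvectors stay strictly between $0$ and $1$. In particular, the zeros of the characteristic polynomial approach neither a Poisson nor a Sine$_\beta$ process.

The infinite matrix has purely singular continuous spectrum. Its $d$-dimensional analogue has no eigenvalues at any disorder strength, as predicted by Levitov.

We also prove the Bogomolny-Giraud conjecture for this model: compressibility and normalized entropy add up to one. The relation holds for any real symmetric matrix with Cauchy diagonal disorder, at energies where the typical local density of states vanishes. The proofs rest on exact formulas for Cauchy averages that mix the two half planes.
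\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the zeros of random characteristic polynomials at an Anderson transition. Two kinds of bulk behavior are well understood. Localized eigenvectors lead to Poisson statistics. Beta ensembles lead to the $\Sineb$ process, the zero set of the stochastic zeta function of Chhaibi, Najnudel and Nikeghbali \cite{CNN} and Valk\'o and Vir\'ag \cite{VV}. At the transition, physics predicts a third kind of behavior. The eigenvectors should be fractal, and on every mesoscopic scale the variance of the number of eigenvalues should be a nontrivial fraction of its Poisson value. See Evers and Mirlin \cite{EM} for a review.

We prove these predictions for the following model. Let $b\ge1$ and $\gamma>0$, and let $|\cdot|$ be the maximum norm on $\Z^d$. Let $H_0$ be a real symmetric matrix indexed by $\Z^d$, with centered Gaussian entries that are independent up to symmetry. Their variances $\sigma_{xy}^2$ depend only on $x-y$. Let $V$ be an independent diagonal matrix of independent standard Cauchy variables $V_x$. The model is
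\begin{equation}\label{e:model}
H=H_0+\gamma V,\qquad \frac{b^{-1}}{(1+|x-y|)^{2d}}\le \sigma_{xy}^2\le \frac{b}{(1+|x-y|)^{2d}}.
\end{equation}
For $d=1$ the matrix $H_0$ is the {\bf critical power-law random band matrix} of Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}.

Consider an $N\times N$ random symmetric matrix with eigenvalues $\lambda_j$ and real orthonormal eigenvectors $\psi_j$. For $z=E+i\eta$ with $\eta>0$, we count the eigenvalues within distance of order $\eta$ from $E$ by
$$
Y(z)=\sum_j k_j(z),\qquad k_j(z)=\frac{\eta}{(\lambda_j-E)^2+\eta^2}.
$$
Up to sign, this is the imaginary part of the logarithmic derivative of the characteristic polynomial. Let $\Ent\psi=-\sum_x\psi(x)^2\log\psi(x)^2$. The {\bf level compressibility} and the {\bf mean eigenvector entropy} are
$$
\chi_N(z)=\frac{2\eta\Var Y(z)}{\ev Y(z)},\qquad
\cS_N(E)=\frac{\ev\sum_j k_j(E+i/N)\Ent\psi_j}{\ev Y(E+i/N)}.
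$$
The compressibility is $1$ for a homogeneous Poisson process, and it vanishes on large scales for $\Sineb$. The entropy is of order one for localized vectors, and it is $\log N$ for flat ones. The limit of $\cS_N/\log N$, if it exists, is called the information dimension $D_1$.

\begin{theorem}[The critical phase]\label{t:main}
Let $d=1$ and restrict \eqref{e:model} to $\{1,\dots,N\}$. For all $b$, $\gamma$ and $E\in\R$ there is $c>0$ so that the following hold.
\begin{enumerate}[(i)]
\item $c\le\chi_N(E+i\eta)\le1-c$ whenever $1/N\le\eta\le c$.
\item $c\log N\le\cS_N(E)\le(1-c)\log N$ for all large $N$.
\item As $N\to\infty$,
$$
\cS_N(E)=\int_{1/N}^1\big(1-\chi_N(E+i\eta)\big)\frac{d\eta}{\eta}+O\big((\log\log N)^2\big).
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:limit}
In the setting of Theorem \ref{t:main}, the zero sets of $z\mapsto\det(H-E-z/N)$ form a tight sequence of point processes. No subsequential limit is a homogeneous Poisson process, or a dilation of $\Sineb$ for any $\beta>0$.
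\end{corollary}

Levitov \cite{Levitov} argued that hopping of size $|x-y|^{-d}$ destroys localization, however strong the disorder is. We confirm this in every dimension.

\begin{theorem}[Spectral type]\label{t:type}
For all $d$, $b$ and $\gamma$, almost surely the operator \eqref{e:model} is essentially self-adjoint on finitely supported vectors and has no eigenvalues. For $d=1,2$ its spectrum is almost surely purely singular continuous.
\end{theorem}

Chalker, Kravtsov and Lerner \cite{CKL} proposed that the compressibility is determined by the fractal properties of the eigenvectors. Bogomolny and Giraud \cite{BG} conjectured the exact relation $\chi+D_1=1$, based on expansions and numerics for several critical ensembles. Theorem \ref{t:main}(iii) is this relation, with $\chi$ averaged over logarithmic scales. It follows from a statement that involves no geometry.

Let $H=H_0+\gamma V$ be any $N\times N$ matrix of this form, and let $G=(H-z)^{-1}$. The Schur complement formula gives $G_{xx}=1/(\gamma V_x-\omega_x)$, where $\omega_x=\omega_x(z)$ does not depend on $V_x$ and $\Im\omega_x\ge\eta$. Define the {\bf escape probability} and its mean by
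\begin{equation}\label{e:T}
T_x(z)=\frac{4\gamma\,\Im\omega_x}{|\omega_x+i\gamma|^2}\in(0,1],\qquad \bar T(z)=\frac1N\sum_x\ev T_x(z).
\end{equation}
Write $\varrho$ for the density of the mean empirical eigenvalue distribution, and set $\phi(t)=t\log(e/t)$.

\begin{theorem}[The Bogomolny-Giraud relation]\label{t:BG}
Let $H_0$ be an $N\times N$ real symmetric matrix, independent of $V$. Assume that its entries are Gaussian and independent up to symmetry, with arbitrary means and with variances in $[0,b]$. Then for $H=H_0+\gamma V$ and all $E\in\R$,
$$
\varrho(E)\left|\cS_N(E)-\int_{1/N}^1\big(1-\chi_N(E+i\eta)\big)\frac{d\eta}{\eta}\right|
\le C+C\int_{1/N}^1\phi\big(\bar T(E+i\eta)\big)\frac{d\eta}{\eta},
$$
where $C$ depends only on $b$ and $\gamma$.
\end{theorem}

The right hand side is $o(\log N)$ if $\bar T(E+i\eta)\to0$ as $\eta\to0$, uniformly in $N\ge1/\eta$. This condition says that the local density of states $\Im G_{xx}$ tends to zero in probability, see \eqref{e:Poisson}. Deterministic $H_0$ is allowed. So the relation also holds at a mobility edge of the Anderson model with Cauchy potential, provided that the typical local density of states vanishes there.

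We know of no earlier proof of these predictions at the critical exponent, for any coupling strength. For faster decay and strong disorder, localization goes back to Aizenman and Molchanov \cite{AM}. Von Soosten and Warzel treat the hierarchical analogue away from the critical exponent \cite{vSW1}. They also prove non-ergodic delocalization for the Rosenzweig-Porter model \cite{vSW2}, where the coupling depends on $N$.

For ordinary band matrices of width $W$, the two sides of the transition at $W^2\asymp N$ are established in the work of Yau and Yin \cite{YY}, Erd\H os and Riabov \cite{ER}, Drogin \cite{Drogin}, and Fan and Zou \cite{FZ}. Ghosal and Remy \cite{GR} construct a crossover process between the two. That crossover is obtained by tuning $W$ to the size of the system. In contrast, \eqref{e:model} is a single operator that is critical on all scales.

Our starting point is the proof of the Borodin-Strahov formulas in \cite{VV}. There, averaging a ratio of secular functions over a Cauchy boundary condition replaces that boundary condition by $\pm i$. In our model this can be done at every site, as was first observed by Lloyd \cite{Lloyd}:
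$$
\ev\Big[\prod_{j}\frac{\det(H-z_j)}{\det(H-w_j)}\,\Big|\,H_0\Big]=\prod_{j}\frac{\det(H_0-i\gamma-z_j)}{\det(H_0-i\gamma-w_j)}\qquad\text{if all }\Im w_j>0.
$$
Such averages cannot tell the phases apart, just as their counterparts in \cite{VV} do not depend on $\beta$. As noted in \cite{VV}, correlations require points in both half planes.

In Section \ref{s:Cauchy} we compute second moments of this mixed type by revealing the Cauchy variables gradually. This gives an exact covariance formula and a Dirichlet principle for the resolvent. The method is a jump process analogue of the Brownian characteristic flow of \cite{vSW2}. It is also inspired by B\"uttiker's model of dephasing by attached reservoirs \cite{Buttiker}. Theorem \ref{t:BG} is proved in Section \ref{s:BG}.

The covariance formula expresses $\chi_N$ through the extent to which a column of $G$ is a multiple of a real vector. In Section \ref{s:rigidity} we show that at criticality this quantity avoids both of its extreme values on every scale. This step is a form of Levitov's resonance mechanism; see Aizenman and Warzel \cite{AW} for a different rigorous approach to resonant delocalization. Section \ref{s:proofs} completes the proofs of Theorems \ref{t:main} and \ref{t:type} and of Corollary \ref{c:limit}.

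Parts of the conjectured picture are not reached here. The constant $\gamma$ may be arbitrarily small, but our proofs do not cover $\gamma=0$. We do not show that $\cS_N/\log N$ or the local point process converges. We also do not treat the other multifractal exponents.

\section{Cauchy averages of the resolvent}\label{s:Cauchy}

In Sections \ref{s:Cauchy}-\ref{s:rigidity} all matrices are indexed by a finite set $\Lambda$ of size $N$. We write $e_x$ for the coordinate vectors and $\|\cdot\|_2$ for the Hilbert-Schmidt norm. For complex random variables, $\Cov(Z,Z')=\ev(Z-\ev Z)\overline{(Z'-\ev Z')}$ and $\Var Z=\Cov(Z,Z)$.

\subsection{Averaging at one site}

If $q$ is standard Cauchy and $F$ is a rational function that is bounded on the closed lower half plane, then the residue theorem gives
\begin{equation}\label{e:Cauchy}
\ev F(q)=F(-i).
\end{equation}
Applied at each site, this yields $\ev[G\,|\,H_0]=(H_0-i\gamma-z)^{-1}$. Hence
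\begin{equation}\label{e:m}
m(z):=\frac{\ev Y(z)}N=\int\frac{\gamma+\eta}{(\lambda-E)^2+(\gamma+\eta)^2}\,\nu(d\lambda),
\end{equation}
where $\nu$ is the mean empirical eigenvalue distribution of $H_0$. In particular $m\le1/\gamma$ and $\pi\varrho(E)=m(E)$. The ratio $m(E+i\eta)/m(E)$ lies between $\gamma/(\gamma+\eta)$ and its inverse.

We call a matrix $M$ {\bf dissipative} with rates $r_x>0$ if $M+i\operatorname{diag}(r_x)$ is real symmetric. Its inverse $G$ is then symmetric, has norm at most $1/\min r_x$, and satisfies the Ward identity
\begin{equation}\label{e:Ward}
\Im G_{xx}=\sum_a r_a|G_{ax}|^2.
\end{equation}
The basic operation of this paper exchanges some dissipation for the same amount of Cauchy disorder.

\begin{lemma}\label{l:site}
Let $M$ be dissipative with rates $r$, let $G=M^{-1}$ and $u=Ge_x$. For $0<s<r_x$ and a standard Cauchy variable $q$ set $\tilde M=M+s(q+i)e_xe_x^t$. This matrix is dissipative with rates $\tilde r_a=r_a-s\ind(a=x)$, and
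$$
\tilde M^{-1}=G+w\,uu^t,\qquad \ev w=0,\qquad \ev|w|^2=\frac{s}{\Im G_{xx}-s|G_{xx}|^2}=\frac{s}{\sum_a\tilde r_a|u_a|^2}.
$$
\end{lemma}

\begin{proof}
With $g=G_{xx}$, the rank one perturbation formula gives $w=-s(q+i)/(1+s(q+i)g)$. This is bounded for $\Im q\le0$ because $\tilde M^{-1}$ is, and it vanishes at $q=-i$. So $\ev w=0$ by \eqref{e:Cauchy}. Next,
$$
\ev|w|^2=\frac1{\pi|g|^2}\int_\R\frac{dv}{|v+i+1/(sg)|^2}=\frac{1}{|g|^2\,\big|1-\Im g/(s|g|^2)\big|}.
$$
By \eqref{e:Ward} we have $\Im g-s|g|^2=\sum_a\tilde r_a|u_a|^2>0$, and the claim follows.
\end{proof}

\subsection{A covariance formula}

For $A\subset\Lambda$ and $0\le s\le\gamma$ let
$$
G^A_s=\big(H_0+((\gamma-s)V-is)\ind_A-i\gamma\ind_{A^c}-z\big)^{-1}.
$$
Thus $G_0^\Lambda=G$, and $G^\Lambda_s$ is the resolvent at $z+is$ of the model with $\gamma$ replaced by $\gamma-s$. The matrix $\gamma V$ has the law of $(\gamma-s)V+sV'$ with an independent copy $V'$. So by \eqref{e:Cauchy}, $G^A_s$ has the law of a conditional expectation of $G^A_0$.

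\begin{proposition}[Covariance formula]\label{p:cov}
Let $H_0$, $X$, $X'$ be deterministic, and write $G_s=G_s^A$. Then
\begin{equation}\label{e:cov}
\Cov(\tr XG_0,\tr X'G_0)=\int_0^\gamma\sum_{x\in A}\ev\,\frac{(G_sXG_s)_{xx}\overline{(G_sX'G_s)_{xx}}}{\Im (G_s)_{xx}}\,ds.
\end{equation}
\end{proposition}

\begin{proof}
Write $V_x=\frac1n\sum_{l=1}^nq_{x,l}$ with independent standard Cauchy variables. We reveal these in $n$ rounds; in round $l$ we reveal $q_{x,l}$, $x\in A$, one at a time. By \eqref{e:Cauchy}, the conditional expectation $F$ of $G_0$ at any step is obtained by setting the unrevealed variables to $-i$. Each step is therefore the operation of Lemma \ref{l:site} with $s=\gamma/n$, and all rates stay at least $\eta$.

Martingale increments are orthogonal, and $|F_{xx}|^2\le\Im F_{xx}/\eta$. So a step at site $x$ contributes
$$
\frac\gamma n\,\ev\Big[\big(1+O(1/n)\big)\frac{(FXF)_{xx}\overline{(FX'F)_{xx}}}{\Im F_{xx}}\Big]
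$$
to the covariance, where $F$ is the value before the step. Consider the compact set of symmetric $F$ with $\|F\|\le1/\eta$ and $\Im F_{xx}\ge\eta\|Fe_x\|^2$. The fraction extends continuously to this set, with value $0$ where $Fe_x=0$. At the start of round $l$, the matrix $F$ has the law of $G_{\gamma(n-l+1)/n}$. Its change during a round tends to zero in probability, uniformly in $l$. Hence the sum of the contributions converges to the integral as $n\to\infty$.
\end{proof}

The {\bf phase rigidity} of a nonzero complex vector is
$$
\xi(u)=\frac{|u^tu|}{\|u\|^2}\in[0,1].
$$
The name comes from the physics of open quantum dots. The value is $1$ exactly when $u$ is a multiple of a real vector. For $G=(H-z)^{-1}$ we write
$$
u_x=Ge_x,\qquad y_x=\Im G_{xx}=\eta\|u_x\|^2,\qquad \xi_x=\xi(u_x)=\eta|(G^2)_{xx}|/y_x.
$$
Let $\kappa_s$ be the value of $\frac1N\sum_x\ev[y_x\xi_x^2]$ when $(\gamma,z)$ is replaced by $(\gamma-s,z+is)$. This replacement does not change $m$, so $0\le\kappa_s\le m(z)$.

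\begin{corollary}\label{c:var}
Let $H_0$ be as in Theorem \ref{t:BG}, let $\eta\le2$, and let $P$ be the coordinate projection to $B\subset\Lambda$. With constants depending only on $b$ and $\gamma$,
\begin{gather}
\Var(\tr PG)\le C|B|/\eta,\label{e:varbound}\\
m(z)\chi_N(z)=\frac\eta N\,\ev\Var(\tr G\,|\,H_0)+O(\eta)=\int_0^\gamma\frac{\eta\,\kappa_s}{(\eta+s)^2}\,ds+O(\eta).\label{e:chi}
\end{gather}
\end{corollary}

\begin{proof}
The conditional mean of $\tr PG$ given $H_0$ is $\tr P(H_0-i\gamma-z)^{-1}$. By the Gaussian Poincar\'e inequality its variance is at most $4b|B|/\gamma^4$. For the conditional variance use \eqref{e:cov} with $A=\Lambda$ and $X=X'=P$. By \eqref{e:Ward},
$$
\sum_x\frac{|(G_sPG_s)_{xx}|^2}{\Im(G_s)_{xx}}\le\sum_x\frac{\|PG_se_x\|^2}{\eta+s}=\frac{\Im\tr PG_s}{(\eta+s)^2}.
$$
Since $\ev\,\Im\tr PG_s\le|B|/\gamma$, this proves \eqref{e:varbound}.

Given $H_0$, formula \eqref{e:Cauchy} shows that $\ev(\tr G)^2=(\ev\tr G)^2$. So the conditional variance of $Y=\Im\tr G$ is half that of $\tr G$. This gives the first equality in \eqref{e:chi}. The second is \eqref{e:cov} with $X=X'=1$.
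\end{proof}

\begin{example}[No hopping]
For $H_0=0$ every $\xi_x$ equals $1$ and the error terms in \eqref{e:chi} are absent. We get $\chi_N=\gamma/(\gamma+\eta)$. Since $\cS_N=0$ and $\int_0^1(1-\chi_N)\,d\eta/\eta<\infty$, this agrees with Theorem \ref{t:BG}.
\end{example}

\subsection{A Dirichlet principle}

The inverse $G$ of a dissipative matrix defines an electrical network with conductances $r_xr_y|G_{xy}|^2$. On average, the operation of Lemma \ref{l:site} acts on this network as a partial star-mesh transformation. Such a transformation can only lower the energy of a function. For $f:\Lambda\to\R$ let
$$
\cD(f)=\sum_{x,y}\ev\big[(H_0)_{xy}^2\big](f_x-f_y)^2.
$$

\begin{proposition}[Dirichlet principle]\label{p:Dirichlet}
Let $A\subset\Lambda$. Set $r_x=\eta$ on $A$ and $r_x=\gamma+\eta$ on $A^c$. Then
$$
\ev\sum_{x,y}r_xr_y|(G^A_0)_{xy}|^2(f_x-f_y)^2\le\gamma^{-2}\cD(f).
$$
\end{proposition}

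\begin{proof}
For a dissipative $M$ with arbitrary rates $r$ let
$$
\cE(M)=\sum_{a,a'}r_ar_{a'}|(M^{-1})_{aa'}|^2(f_a-f_{a'})^2.
$$
In the setting of Lemma \ref{l:site} put $p_a=\tilde r_a|u_a|^2$, $Z=\sum_ap_a$ and $\bar f=Z^{-1}\sum_ap_af_a$. The lemma gives
$$
\ev|(\tilde M^{-1})_{aa'}|^2=|G_{aa'}|^2+s|u_a|^2|u_{a'}|^2/Z.
$$
Only the rate at $x$ has changed, so
\begin{align*}
\ev\,\cE(\tilde M)-\cE(M)&=-2s\sum_ap_a(f_a-f_x)^2+\frac sZ\sum_{a,a'}p_ap_{a'}(f_a-f_{a'})^2\\
&=-2sZ(f_x-\bar f)^2\le0.
\end{align*}
Now condition on $H_0$ and start from $M=H_0-i\gamma-z$. Applying the operation with $s=\gamma$ at each site of $A$ produces $(G_0^A)^{-1}$. Regard $f$ as a diagonal matrix. Since $[M^{-1},f]=-M^{-1}[H_0,f]M^{-1}$, the initial energy is
\[
\cE(M)=(\gamma+\eta)^2\|[M^{-1},f]\|_2^2\le(\gamma+\eta)^{-2}\|[H_0,f]\|_2^2.\qedhere
\]
\end{proof}

Fix a site $a$, and let $\ev_a$ denote the average over $V_a$ only. Set $\hat G=\ev_aG=G_0^{\Lambda\setminus\{a\}}$. Then $\hat G_{aa}=-1/(\omega_a+i\gamma)$, so $\Im\hat G_{aa}=(\gamma+\Im\omega_a)|\hat G_{aa}|^2$. Comparing this with \eqref{e:Ward} gives
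\begin{equation}\label{e:T2}
T_a=4\gamma\,\Im\omega_a\,|\hat G_{aa}|^2=4\gamma\eta\|\hat Ge_a\|^2.
\end{equation}

\begin{corollary}\label{c:escape}
If $f_a=1$ and $f$ vanishes outside a set $U$, then
$$
\ev T_a(z)\le4\eta|U|/\gamma+2\gamma^{-2}\cD(f).
$$
\end{corollary}

\begin{proof}
By \eqref{e:Ward} we have $\gamma\,\ev|\hat G_{ax}|^2\le\ev\,\Im\hat G_{xx}\le1/\gamma$. This bounds the contribution of the coordinates $x\in U$ to \eqref{e:T2}. For the other coordinates use Proposition \ref{p:Dirichlet} with $A=\Lambda\setminus\{a\}$, and keep only the pairs $(a,x)$ and $(x,a)$ with $x\notin U$.
\end{proof}

\section{Compressibility and eigenvector entropy}\label{s:BG}

In this section we prove Theorem \ref{t:BG}. Constants depend only on $b$ and $\gamma$. We compare both the eigenvector entropy and the compressibility to the entropy of the local density of states,
$$
h(z)=\frac1N\sum_x\ev[y_x\log y_x].
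$$

\subsection{The entropy of the local density of states}

\begin{lemma}\label{l:entropy}
At $z=E+i/N$ we have $m(z)\big(\log N-\cS_N(E)\big)=h(z)+O(1)$.
\end{lemma}

\begin{proof}
The array $n_{jx}=k_j\psi_j(x)^2$ has row sums $k_j$, column sums $y_x$ and total mass $Y$. It satisfies
$$
\sum_{j,x} n_{jx}\log n_{jx}=\sum_jk_j\log k_j-\sum_jk_j\Ent\psi_j.
$$
We have $n_{jx}\le y_x$, and $\sum n_{jx}\log(n_{jx}Y/(k_jy_x))\ge0$ by Jensen's inequality. These two facts give
$$
\sum_jk_j\log k_j\le\sum_xy_x\log y_x+\sum_jk_j\Ent\psi_j\le Y\log Y.
$$
Subtract $Y\log N$ and take expectations. On the right, $\ev Y\log(Y/N)\le\ev Y^2/N\le CN$ by \eqref{e:varbound}. On the left, $\varrho\le1/(\pi\gamma)$ implies
\[
\ev\sum_jk_j\log(k_j/N)\ge-\frac{N}{\pi\gamma}\int_\R\frac{\log(1+v^2)}{1+v^2}\,dv.\qedhere
\]
\end{proof}

Define $p_a=\gamma/|\omega_a+i\gamma|^2\le1/\gamma$. Then $T_a=4p_a\Im\omega_a$ and $\ev_ay_a=p_a+T_a/(4\gamma)$.

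\begin{lemma}\label{l:ylogy}
For every $z$ and $a$ we have $\ev_a[y_a\log y_a]=-p_a\log T_a+O(1)$.
\end{lemma}

\begin{proof}
We drop the index $a$. The map $v\mapsto(v-i\gamma)/(v+i\gamma)$ sends $\gamma V$ to a uniform point $e^{i\theta}$ of the unit circle. It sends $\omega$ to a point $\alpha$ of the disk with $1-|\alpha|^2=T$. In these variables
\begin{equation}\label{e:Poisson}
y=\frac{\Im\omega}{|\gamma V-\omega|^2}=\frac1{\gamma(1+V^2)}\cdot\frac{T}{|e^{i\theta}-\alpha|^2}.
\end{equation}
It follows that $yT\le4/\gamma$, and that
$$
\ev_ay^{3/4}\le CT^{3/4}(1-|\alpha|)^{-1/2}\le CT^{1/4}.
$$
The first bound gives $\ev_a[y\log(yT)]\le C$. The second, together with $\log v\ge-4v^{-1/4}$, gives $\ev_a[y\log(yT)]\ge-C$. Hence $\ev_a[y\log y]=-(\ev_ay)\log T+O(1)$. This proves the claim, since $T\log T$ is bounded.
\end{proof}

\subsection{The compressibility as a derivative}

The next proposition identifies the compressibility with the rate at which $h$ grows on the logarithmic scale.

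\begin{proposition}\label{p:derivative}
For $z=E+i\eta$ with $\eta\le1$,
$$
m(z)\chi_N(z)=\frac1N\sum_a\ev\big[\eta\,\partial_\eta(p_a\log T_a)\big]+O\big(\eta+\phi(\bar T(z))\big).
$$
The random variables in square brackets are uniformly bounded.
\end{proposition}

\begin{proof}
The function $\phi$ is concave. So by \eqref{e:chi} it suffices to show, for deterministic $H_0$ and a fixed site $a$, that
\begin{equation}\label{e:goal}
\eta\,\Re\Cov(G_{aa},\tr G)=\ev\big[\eta\,\partial_\eta(p\log T)\big]+O\big(\phi(\ev T)\big).
\end{equation}
We have again dropped the index $a$. Averaging over $V_a$ first, we get
\begin{equation}\label{e:split}
\Cov(G_{aa},\tr G)=\ev\Cov_a(G_{aa},\tr G)+\Cov(\hat G_{aa},\tr\hat G).
\end{equation}

Consider the first term, and set $\Gamma=\Im\omega$. The determinant $\det(H-z)$ is the product of $\gamma V_a-\omega$ and a minor that does not depend on $V_a$. Its logarithmic derivative shows that $\tr G-\omega'G_{aa}$ does not depend on $V_a$. Since $|G_{aa}|^2=y/\Gamma$,
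$$
\Var_aG_{aa}=\Im\hat G_{aa}/\Gamma-|\hat G_{aa}|^2=p/\Gamma.
$$
We have $\Re\omega'=\partial_\eta\Gamma$ and $T=4p\Gamma$. Therefore
$$
\Re\Cov_a(G_{aa},\tr G)=p\,\partial_\eta\log\Gamma=\partial_\eta(p\log T)-(1+\log T)\,\partial_\eta p.
$$
The function $\omega$ maps the upper half plane to itself, so $\eta|\omega'|\le\Gamma$. This gives $\eta|\partial_\eta\log\Gamma|\le1$ and
$$
\eta|\partial_\eta p|\le\frac{2\gamma\Gamma}{|\omega+i\gamma|^3}\le\frac T{2\gamma}.
$$
Thus $\eta\,\partial_\eta(p\log T)$ is bounded, and it differs from $\eta\,\Re\Cov_a(G_{aa},\tr G)$ by $O(\phi(T))$. By Jensen's inequality, $\ev\phi(T)\le\phi(\ev T)$.

For the second term of \eqref{e:split} apply Proposition \ref{p:cov} with $A=\Lambda\setminus\{a\}$, $X=e_ae_a^t$ and $X'=1$. All rates of $G_s^{-1}$ are at least $\eta+s$, so $|(G_s^2)_{xx}|\le\Im(G_s)_{xx}/(\eta+s)$. Hence
$$
|\Cov(\hat G_{aa},\tr\hat G)|\le\int_0^\gamma\ev\sum_{x\ne a}|(G_s)_{ax}|^2\,\frac{ds}{\eta+s}.
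$$
We bound the expectation in two ways. With $g=(G_s)_{aa}$, the identity \eqref{e:Ward} gives
$$
(\eta+s)\sum_{x\ne a}|(G_s)_{ax}|^2\le|g|-\gamma|g|^2\le\frac1{4\gamma}.
$$
Also, $G_s$ has the law of a conditional expectation of $\hat G$, so $\ev\|G_se_a\|^2\le\ev T/(4\gamma\eta)$ by \eqref{e:T2}. Together,
$$
\eta\,|\Cov(\hat G_{aa},\tr\hat G)|\le\frac1{4\gamma}\int_0^\infty\min\Big(\ev T,\frac\eta{\eta+s}\Big)\frac{ds}{\eta+s}=\frac{\phi(\ev T)}{4\gamma}.
$$
This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BG}]
Integrate Proposition \ref{p:derivative} over $[1/N,1]$ with respect to $d\eta/\eta$. At $\eta=1$ we have $4p_a\le T_a\le1$, so $p_a\log T_a$ is bounded. At $\eta=1/N$ we use Lemma \ref{l:ylogy}. The result is
$$
\int_{1/N}^1(m\chi_N)(E+i\eta)\frac{d\eta}\eta=h(E+i/N)+O\Big(1+\int_{1/N}^1\phi\big(\bar T(E+i\eta)\big)\frac{d\eta}\eta\Big).
$$
By \eqref{e:m} we have $m(E+i/N)=(1+O(\eta))\,m(E+i\eta)$ in this range, and $m\chi_N$ is bounded by \eqref{e:chi}. So the left hand side is $m(E+i/N)\int_{1/N}^1\chi_N\,d\eta/\eta+O(1)$. The theorem follows from Lemma \ref{l:entropy} and $\varrho(E)\le Cm(E+i/N)$.
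\end{proof}

\section{The phase rigidity at criticality}\label{s:rigidity}

The exponent in \eqref{e:model} is critical in the following sense. On a box of volume $1/\eta$, the matrix contains an independent GOE component with entries of order $\eta$, the level spacing of the box. We show that this component moves the phase rigidity away from $0$ and $1$.

\subsection{The effect of a small GOE perturbation}

Let $B\subset\Lambda$ with coordinate projection $P$. Let $\Phi_t$ be real symmetric matrix Brownian motion supported on $B\times B$, with $\Var(\Phi_t)_{xy}=\eta^2t(1+\ind(x=y))$.

\begin{lemma}\label{l:GOE}
Fix $K\ge1$. Let $H'$ be a deterministic real symmetric matrix so that $G=(H'-z)^{-1}$ satisfies
\begin{equation}\label{e:good}
\eta|\tr PG|\le K^2,\qquad \eta^2\tr P(\Im G)^2\ge2.
\end{equation}
Set $u=Ge_x$ and $u(t)=(H'+\Phi_t-z)^{-1}e_x$. The following hold with probability $1-o(1)$ as $t\to0$, where the rate depends only on $K$.
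\begin{enumerate}[(a)]
\item $\|u(t)-u\|\le t^{1/4}\|u\|$.
\item If $\|(1-P)u\|\le\|u\|/8$, then $\xi(u(t))\le1-t^2$.
\item If $\|(1-P)u\|\le\|u\|/8$ and $\eta\|(1-P)Gu\|\le\|u\|/8$, then $\xi(u(t))\ge t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first justify first order perturbation theory. In this proof $G_s=(H'+\Phi_s-z)^{-1}$ and $t\le1$. By It\^o's formula,
$$
dG_s=-G_s\,d\Phi_s\,G_s+D_sG_s\,ds,\qquad D_s=\eta^2G_s\big((\tr PG_s)P+PG_sP\big).
$$
Let $\tau$ be the first time that $\eta|\tr PG_s|=2K^2$. Up to time $\tau$ we have
$$
\|D_s\|\le2K^2+1,\qquad \eta^2\|G_sP\|_2^2=\eta\,\Im\tr PG_s\le2K^2.
$$
In this time interval the process $\eta\tr PG_s$ has quadratic variation rate at most $2\eta^4\|G_sPG_s\|_2^2\le4K^2$. Its drift is at most $(2K^2+1)\eta^2\|G_sP\|_2^2\le C_K$. Hence $\pr(\tau<t)\le C_Kt$.

For a fixed matrix $X$, the process $U_s=G_sX$ solves $dU_s=-G_s\,d\Phi_s\,U_s+D_sU_s\,ds$. Before $\tau$, its total quadratic variation rate is at most $2\eta^2\|G_sP\|_2^2\|U_s\|_2^2\le4K^2\|U_s\|_2^2$. Gronwall's inequality gives
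$$
\ev\|U_{t\wedge\tau}-U_0\|_2^2\le C_Kt\|U_0\|_2^2.
$$
We use this with $X=e_x$ and $X=P$ to estimate the right hand side of
$$
u(t)-u+G\Phi_tu=-\int_0^t(G_s-G)P\,d\Phi_s\,u-\int_0^tG_sP\,d\Phi_s\,(u(s)-u)+\int_0^tD_su(s)\,ds.
$$
When stopped at $\tau$, each of the three terms has second moment at most $C_Kt^2\|u\|^2$.

Multiply $u$ and $u(t)$ by the same complex constant, so that $u=v+iv'$ with real orthogonal vectors satisfying $\|v'\|\le\|v\|=1$. This does not affect the claims. Write $O_P(t^\alpha)$ for a quantity whose norm divided by $t^\alpha$ is tight as $t\to0$, uniformly for fixed $K$. We have shown that
\begin{equation}\label{e:expand}
u(t)=u-G\Phi_tu+O_P(t).
\end{equation}
Moreover, $\ev\|G\Phi_tw\|^2\le2K^2t\|w\|^2$ for every fixed vector $w$. This proves (a).

For (b) and (c) we use a small ball estimate. Let $Z$ be a Gaussian vector with arbitrary mean, whose covariance has eigenvalues $\ell_j$. Then
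\begin{equation}\label{e:ball}
\pr(\|Z\|\le r)\le e^{1/2}\,\ev e^{-\|Z\|^2/(2r^2)}\le e^{1/2}\prod_j(1+\ell_j/r^2)^{-1/2}\le\frac{2r}{(\sum_j\ell_j)^{1/2}}.
\end{equation}

We prove (b). Let $\Delta(w)=\|\Re w\wedge\Im w\|$ be the area spanned by the real and imaginary parts of $w$. Then $1-\xi(w)^2=4\Delta(w)^2/\|w\|^4$. So it suffices to show that $\Delta(u(t))\ge t^{2/3}/2$ with probability $1-o(1)$. If $\|v'\|\ge t^{1/4}$, this follows from $\Delta(u(t))=\|v'\|+O_P(t^{1/2})$.

Suppose that $\|v'\|<t^{1/4}$, and let $\Pi$ be the projection to the orthogonal complement of $v$. By \eqref{e:expand},
$$
\Re u(t)=v+O_P(t^{1/2}),\qquad \Im u(t)=v'-(\Im G)\Phi_tv+O_P(t^{3/4}).
$$
Hence $\Delta(u(t))=\|Z\|+O_P(t^{3/4})$ with the Gaussian vector $Z=v'-\Pi(\Im G)\Phi_tv$. The covariance of $\Phi_tv$ is at least $\eta^2t\|Pv\|^2P$, and $\|Pv\|\ge1/2$ by assumption. Since $\|\eta\,\Im G\|\le1$, the total variance of $Z$ is at least
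$$
\tfrac t4\,\|\Pi\,\eta(\Im G)P\|_2^2\ge\tfrac t4\big(\eta^2\tr P(\Im G)^2-1\big)\ge\tfrac t4.
$$
By \eqref{e:ball} we have $\pr(\|Z\|\le t^{2/3})\le4t^{1/6}$, and (b) follows.

We prove (c). If $\xi(u)\ge1/2$, it follows from (a). Otherwise take the $(x,x)$ entry of the identity $\Re G^2=G^*G-2\eta^2(G^*G)^2$. It gives $2\eta^2\|Gu\|^2\ge(1-\xi(u))\|u\|^2$, so $\eta\|Gu\|\ge\|u\|/2$. By our assumptions $\eta\|PGu\|\ge3/8$ and $\|Pu\|\ge7/8$. By \eqref{e:expand},
$$
u(t)^tu(t)=u^tu-2(Gu)^t\Phi_tu+O_P(t).
$$
The Gaussian variable $(Gu)^t\Phi_tu$ has total variance at least $\eta^2t\|PGu\|^2\|Pu\|^2\ge t/10$. By \eqref{e:ball} we have $|u(t)^tu(t)|\ge t^{2/3}/2$ with probability $1-o(1)$, which implies (c).
\end{proof}

\subsection{Bounds on every scale}

Now let $H$ be the restriction of \eqref{e:model} to a finite set $\Lambda\subset\Z^d$. Constants may depend on $d$ and $b$. They are uniform for $(E,\gamma)$ in compact subsets of $\R\times(0,\infty)$. By \eqref{e:Cauchy} and Jensen's inequality, for $\eta\le1$ we have
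\begin{equation}\label{e:dos}
\frac1\gamma\ge\ev y_x\ge\frac{\gamma+\eta}{(\gamma+\eta)^2+\ev\|(H_0-E)e_x\|^2}\ge c_0>0.
\end{equation}

Given $K\ge1$ and $\eta\le1$, set $R=\lceil(K/\eta)^{1/d}\rceil$. A {\bf block} is a box $I\subset\Lambda$ with at least $R$ and fewer than $2R$ sites on each side. For a block $I$, let $B=\{y\in\Lambda:\dist(y,I)<R\}$, and let $P$ be the projection to $B$. Note that $K\le\eta|I|\le\eta|B|\le8^dK$.

\begin{proposition}\label{p:rigidity}
There is $\eta_0>0$ with the following property. For every $\eps>0$ there are $K\ge1$ and $\delta>0$ so that for all $\eta\le\eta_0$, all $\Lambda$ and all blocks $I$,
\begin{equation}\label{e:alld}
\frac1{|I|}\sum_{x\in I}\ev\Big[y_x\ind\big(\xi_x>1-\delta,\ \|(1-P)u_x\|<\|u_x\|/16\big)\Big]\le\eps.
\end{equation}
If $d=1$, then also
\begin{equation}\label{e:d1}
\frac1{|I|}\sum_{x\in I}\ev\Big[y_x\ind\big(\xi_x\notin[\delta,1-\delta]\big)\Big]\le\eps.
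\end{equation}
\end{proposition}

\begin{proof}
On $B\times B$ we have $\sigma_{xy}^2\ge c\eta^2/K^2$. So for small $t$, depending only on $K$, we can write $H=H'+\Phi_t$ with independent summands. Here $H'=H_0'+\gamma V$, and $H_0'$ is a centered Gaussian matrix with smaller variances than $H_0$. The bounds \eqref{e:varbound}, \eqref{e:dos} and Proposition \ref{p:Dirichlet} all apply to $H'$. We mark the quantities that belong to $H'$ with a prime. For a family of events $\cA=(\cA_x)_{x\in I}$ let
$$
Q(\cA)=\frac1{|I|}\sum_{x\in I}\ev[y_x\ind(\cA_x)],\qquad Q'(\cA)=\frac1{|I|}\sum_{x\in I}\ev[y'_x\ind(\cA_x)].
$$
The total masses $|Q|$ and $|Q'|$ are at most $1/\gamma$. By \eqref{e:Cauchy} and the resolvent identity, they differ by at most $\gamma^{-2}\ev\|\Phi_t\|\le C\eta\sqrt{t|B|}\le C\sqrt{Kt}$.

We first check \eqref{e:good}. The variable $\eta\tr PG'$ has mean $O(K)$, and it has variance $O(K)$ by \eqref{e:varbound}. Next, we have the identity
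$$
\eta^2\tr P(\Im G')^2=\tfrac12\,\eta\,\Im\tr PG'-\tfrac12\,\eta^2\,\Re\tr P(G')^2.
$$
The matrix $(G')^2$ is the $z$-derivative of $G'$. So Cauchy's formula on a circle of radius $\eta/2$ and \eqref{e:varbound} show that this expression has variance $O(K)$. Its mean is at least $\frac12\eta|B|(c_0-\eta/\gamma^2)$, which is at least $c_0K/4$ if $\eta_0$ is small. By Chebyshev's inequality, for large $K$ the condition \eqref{e:good} fails for $H'$ with probability at most $C/K$. The variable $|I|^{-1}\sum_{x\in I}y'_x$ is bounded in $L^2$ by \eqref{e:varbound}. So the failure of \eqref{e:good} has $Q'$-measure at most $CK^{-1/2}$.

For $d=1$ we also check the assumptions of Lemma \ref{l:GOE}(c). The function $f_y=(1-\dist(y,I)/R)^+$ equals $1$ on $I$ and vanishes outside $B$. Its energy satisfies
$$
\cD(f)\le C|B|\sum_{r\ge1}r^{-2}\min(1,r^2/R^2)\le C.
$$
Proposition \ref{p:Dirichlet} with $A=\Lambda$ gives $\sum_{x\in I}\ev\|(1-P)u'_x\|^2\le C/\eta^2$. The same bound holds at all spectral parameters within distance $\eta/2$ of $z$. Since $G'u'_x$ is the $z$-derivative of $u'_x$, Cauchy's formula yields
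$$
\frac\eta{|I|}\sum_{x\in I}\ev\Big[\|(1-P)u'_x\|^2+\eta^2\|(1-P)G'u'_x\|^2\Big]\le\frac C{\eta|I|}\le\frac CK.
$$
Recall that $y_x'=\eta\|u_x'\|^2$. By Markov's inequality, the assumptions of Lemma \ref{l:GOE}(c) fail on a set of $Q'$-measure at most $C/K$.

Let $\cA_x$ be the event in \eqref{e:alld}, or for $d=1$ the event in \eqref{e:d1}. Fix $(x,H')$ outside the exceptional sets above. We claim that with conditional probability $1-o(1)$ as $t\to0$, we have $y_x\ge(1-t^{1/4})^2y'_x$, and $\cA_x$ with $\delta=t^2$ does not occur. For \eqref{e:d1} this is Lemma \ref{l:GOE}. For \eqref{e:alld} there are two cases. If $\|(1-P)u_x'\|\le\|u_x'\|/8$, then part (b) of the lemma rules out the first condition of $\cA_x$. Otherwise part (a) rules out the second.

It follows that $Q(\cA^c)\ge(1-o(1))(|Q'|-CK^{-1/2})$. Comparing the total masses gives $Q(\cA)\le CK^{-1/2}+o(1)$. Choose $K$ large, and then $t$ small.
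\end{proof}

\section{Properties of the critical model}\label{s:proofs}

\subsection{Level statistics and eigenvectors}

\begin{proof}[Proof of Theorem \ref{t:main}]
For (i), apply Proposition \ref{p:rigidity} with $\eps=c_0/2$, uniformly for Cauchy scales in $[\gamma/2,\gamma]$. Let $\eta\ge1/N$ satisfy $(2K+1)\eta\le\min(\eta_0,\gamma/2)$, and let $s\in[K\eta,2K\eta]$. At height $\eta+s$ we have $R\le N$, so $\{1,\dots,N\}$ can be partitioned into blocks. Sum \eqref{e:d1} over these blocks, with parameters $(\gamma-s,z+is)$. Since $m=m(z)\ge c_0$, we get
$$
\delta^2m/2\le\kappa_s\le(1-\delta/2)\,m.
$$
For all other $s$ we have $0\le\kappa_s\le m$. The measure $\eta(\eta+s)^{-2}ds$ in \eqref{e:chi} has total mass at most $1$, and it gives mass at least $1/(6K)$ to $[K\eta,2K\eta]$. Hence
$$
\frac{\delta^2}{12K}-C\eta\le\chi_N(z)\le1-\frac{\delta}{12K}+C\eta,
$$
which proves (i).

For (iii), let $L\ge2$ and $f_x=\big(1-\log(1+|x-a|)/\log L\big)^+$. For all $j\ge0$ we have
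$$
\sum_{k>j}\frac{1}{(k-j)^2}\log^2\frac{1+k}{1+j}\le\frac C{1+j}.
$$
Summing this over $j<L$ gives $\cD(f)\le C/\log L$. Corollary \ref{c:escape} with $L=\eta^{-1/2}$ shows that
\begin{equation}\label{e:Tlog}
\ev T_a(E+i\eta)\le\frac{C}{\log(1/\eta)},\qquad \eta\le1/4,
\end{equation}
uniformly in $a$ and in the volume. So the right hand side in Theorem \ref{t:BG} is $O((\log\log N)^2)$. Since $\pi\varrho(E)\ge c_0$, this proves (iii).

Finally, $\chi_N$ is bounded for $\eta\le1$ by \eqref{e:chi} and \eqref{e:dos}. So (i) and (iii) imply (ii), after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:limit}]
The process $\Xi_N=\{N(\lambda_j-E)\}$ has intensity at most $1/(\pi\gamma)$, which gives tightness. For a point process $\Xi$ and $r\ge1$ let $L_r(\Xi)=\sum_{x\in\Xi}r/(x^2+r^2)$. Then $L_r(\Xi_N)=Y(E+ir/N)/N$. By Theorem \ref{t:main}(i), for large $N$ the process $\Xi=\Xi_N$ satisfies
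\begin{equation}\label{e:Fano}
c\le\frac{2r\Var L_r(\Xi)}{\ev L_r(\Xi)}\le1-c,\qquad \ev L_r(\Xi)\ge c_0.
\end{equation}

We check that the first two moments of $L_r$ pass to subsequential limits. The points with $|x|\ge M$ contribute at most $2rL_M/M$ to $L_r$. By \eqref{e:varbound} this has $L^2$ norm at most $Cr/M$, uniformly in $N\ge M$. For the remaining points we use the higher order Minami estimate \cite{GV,BHS}. It states that for a fixed $N\times N$ symmetric matrix plus an i.i.d.\ diagonal with density at most $\rho_0$, the $k$th factorial moment of the number of eigenvalues in an interval $J$ is at most $(\pi\rho_0N|J|)^k$. The cases $k\le3$ give the required uniform integrability. So every limit point satisfies \eqref{e:Fano} for all $r\ge1$.

For a homogeneous Poisson process the ratio in \eqref{e:Fano} equals $1$. For $\Sineb$, the counting function $n(\lambda)$ satisfies $\ev(n(\lambda)-\lambda/2\pi)^2\le C\log^2(2+|\lambda|)$, by the exponential moment bounds in Section 6 of \cite{VV}. Integration by parts gives $\Var L_r=O(r^{-2}\log^2r)$, so the ratio tends to $0$ as $r\to\infty$. The same holds for every dilation.
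\end{proof}

\subsection{The spectrum of the infinite matrix}

\begin{proof}[Proof of Theorem \ref{t:type}]
The columns of $H$ are almost surely in $\ell^2$, so $H$ is defined and symmetric on finitely supported vectors. Let $f_x=\min(1,(2-|x|/L)^+)$ and $X=[H_0,f]$. The row variances $v_x=\sum_y\sigma_{xy}^2(f_x-f_y)^2$ of $X$ satisfy $v_x\le C/L$ and $\sum_xv_x\le CL^{d-1}$. The noncommutative Khintchine inequality \cite{LP} gives
$$
\ev\tr(X^tX)^k\le C_k\tr(\ev X^tX)^k=C_k\sum_xv_x^k\le C_k'L^{d-k}.
$$
Taking $k=d+1$, we see that $\|X\|\to0$ almost surely along a sequence $L\to\infty$. If $\psi\in\ell^2$ and $H^*\psi=\pm i\psi$, then $(H\mp i)f\psi=X\psi$. This implies $\|f\psi\|\le\|X\|\|\psi\|$, so $\psi=0$. Hence $H$ is essentially self-adjoint.

As a consequence, the restrictions of $H$ to boxes $\Lambda\uparrow\Z^d$ converge to $H$ in the strong resolvent sense. So $u_x$, $y_x$, $\xi_x$ and $T_x$ converge almost surely to their infinite volume versions. Let $\mu$ be the spectral measure of $H$ at $e_0$. By stationarity it suffices to prove the claims for $\mu$.

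We show that $\mu$ has no atoms. Fix a bounded open interval $J$ and $\eps>0$. Take $K$ and $\delta$ from Proposition \ref{p:rigidity}, uniformly for $E\in J$. Let $\cA(z)$ be the event that $\xi_0>1-\delta$ and the restriction of $u_0$ to $\{|y|\ge R\}$ has norm less than $\|u_0\|/16$. These are open conditions. So \eqref{e:alld}, Fatou's lemma and stationarity give $\ev[y_0\ind(\cA(z))]\le\eps$ in infinite volume, for $E\in J$ and $\eta\le\eta_0$. Now $y_0$ is the Poisson integral of $\mu$, up to a factor $\pi$. Integrating over $E\in J$ we get
$$
\ev\int\mu(d\lambda)\int_\R\ind(\lambda+\eta r\in J)\,\ind\big(\cA(\lambda+\eta(r+i))\big)\frac{dr}{1+r^2}\le\eps|J|.
$$
Let $\lambda$ be an atom of $\mu$, and let $z=\lambda+\eta(r+i)$ with $\eta\to0$. Then $(\lambda-z)u_0$ converges to the projection of $e_0$ to the eigenspace of $\lambda$, which is a nonzero real vector. At the same time $R\to\infty$. So $\cA(z)$ holds for all small $\eta$. By Fatou's lemma, the expected mass of the atoms in $J$ is at most $\eps|J|/\pi$. Since $\eps$ and $J$ are arbitrary, almost surely there are no atoms.

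Now let $d\le2$. We claim that $\ev T_0(E+i\eta)\to0$ as $\eta\to0$, for every $E$. For $d=1$ this is \eqref{e:Tlog}. For $d=2$ and small $k\in\R^2$ we have
$$
\sum_x\sigma_{0x}^2(1-\cos k\cdot x)\le C|k|^2\log(1/|k|).
$$
The reciprocal of the right hand side is not integrable at $0$. By the Chung-Fuchs criterion, the random walk with conductances $\sigma_{xy}^2$ is recurrent. By the classical Dirichlet principle there are finitely supported functions $f$ with $f_0=1$ and arbitrarily small $\cD(f)$. Corollary \ref{c:escape} now gives the claim.

For almost every $E$, the finite limit $G_{00}(E+i0)$ exists almost surely. If its imaginary part is positive, then $\omega_0$ has a limit in the open upper half plane, and $T_0$ has a positive limit. By the claim this has probability zero. By Fubini's theorem, almost surely $\Im G_{00}(E+i0)=0$ for almost every $E$. So $\mu$ has no absolutely continuous part.
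\end{proof}

\begin{remark}
The last two paragraphs use only the symmetry of the real matrix $H_0$ and the recurrence of its network. The absence of eigenvalues uses the lower bound in \eqref{e:model} instead. Among one-dimensional variance profiles $|x-y|^{-\alpha}$, the first argument needs $\alpha\ge2$ and the second needs $\alpha\le2$. The critical model is the one to which both apply.
\end{remark}

\end{document}
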